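\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}

\title{Homotopy types of dual complexes of degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we show that on the dual complex of a projective semistable degeneration, in any characteristic, a product of harmonic forms is harmonic. It follows that if the dual complex of a proper semistable degeneration is homotopy equivalent to a closed oriented $n$-manifold $M$, then $H^*(M,\Q)$ is a subring of the cohomology of the $n$-torus. We also show that the $L^2$-Betti numbers of $M$ vanish if $\pi_1(M)$ is infinite, and that the closed non-positively curved manifolds which occur are exactly the flat ones. The two-dimensional case proves a conjecture of Cartwright.
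\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper is concerned with the question of which homotopy types occur as dual complexes of semistable degenerations, or equivalently as Berkovich spaces of smooth and proper varieties with semistable reduction (see \cite{Ber99,Pay15}). Koll\'ar showed in \cite{Kol14} that any finite simplicial complex is the dual complex of a projective simple normal crossings variety, so any restriction has to come from the existence of a smoothing. One such restriction was found by Cartwright in \cite{Car16}: the dual complex of a degeneration of surfaces cannot be homeomorphic to a closed surface of negative Euler characteristic. He conjectured that it cannot be homotopy equivalent to one either, and proved this for certain complexes obtained from a surface by attaching extra cells. We will prove this conjecture, together with analogues in all dimensions.

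We first consider a projective special fibre, with dual complex $\Delta$. A simplicial cocycle on $\Delta$ is the same thing as a differential form which is constant on each cell, and the degrees of the strata give a notion of harmonicity for these forms. The main point (Theorem \ref{product}) is that the wedge product of harmonic forms is harmonic, even with coefficients in local systems of Hilbert spaces. Consequently, every non-zero class in $H^n(\Delta,\Q)$ is detected by a ring homomorphism to an exterior algebra on $n$ generators. The only geometric input is the Hodge index theorem for divisors, so the characteristic is arbitrary and the generic fibre need not be algebraic. Using alterations, the statement about cohomology rings extends to proper degenerations.

We then apply this to manifolds. Suppose that the dual complex of a proper degeneration, of any relative dimension, is homotopy equivalent to a closed oriented $n$-manifold $M$. We show that $H^*(M,\Q)$ embeds into $\Lambda^*\Q^n$, which gives the sharp bound $b_i(M)\leq\binom{n}{i}$ (Theorem \ref{betti}). This excludes many simply connected and formal spaces, for example the $4$-manifold underlying a K3 surface. Infinite dimensional coefficients allow us to treat manifolds whose finite covers are not known to have any interesting cohomology. We prove that if $\pi_1(M)$ is infinite then all $L^2$-Betti numbers of $M$ vanish, and that if $M$ is non-positively curved then it is flat (Theorem \ref{npc}). Conversely, all flat manifolds occur. We do not obtain a characterization of all the homotopy types of dual complexes.

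Several of the ideas we use have appeared elsewhere. Summing local quadratic forms over the cells of a complex is Garland's method \cite{Gar73}, and harmonic cochains are related to residues of differential forms in de Shalit's work on buildings \cite{dS01}. Additively, our description of harmonic forms is the extreme weight part of the weight-monodromy isomorphism, which over $\C$ is contained in \cite{GNA90}; a tropical form of the monodromy map is studied by Liu in \cite{Liu19}. It is the multiplicative structure which produces the obstructions. Theorem \ref{betti} has the same conclusion as the theorems of Prywes \cite{Pry19} and Heikkil\"a--Pankka \cite{HP25} on quasiregularly elliptic manifolds, and Proposition \ref{finitedim} is a version, in all degrees, of Shalom's property $H_{FD}$ from \cite{Sha04}.

\section{Dual complexes and piecewise constant forms}

In this section we fix notation for dual complexes, and describe the wedge product of cocycles.

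Let $k$ be an algebraically closed field, and $X=\bigcup_i X_i$ a proper simple normal crossings variety over $k$ of pure dimension $d$, not necessarily connected. A stratum is a connected component of an intersection of some of the $X_i$, and all strata are smooth. The dual complex $\Delta$ of $X$ has an $n$-cell $\sigma$ for each stratum $X_\sigma$ of dimension $d-n$. This cell is a simplex, whose $n+1$ distinct vertices correspond to the components containing $X_\sigma$. Different cells may have the same vertices, but a face of a given cell is determined by its vertices. We will write $\rho<\sigma$ if $\rho$ is a face of $\sigma$ of codimension one, and $v_{\sigma/\rho}$ for the remaining vertex. In this case $X_\sigma$ is a smooth divisor in $X_\rho$.

We will denote by $N^1(-)$ the group of $\Q$-divisors modulo numerical equivalence. If $\dim\sigma\geq1$ and $u$ is a vertex of $\sigma$, let $\nu_{\sigma,u}\in N^1(X_\sigma)$ be the class of the normal bundle of $X_\sigma$ in $X_{\sigma\setminus u}$. By transversality these classes are compatible with restriction to smaller strata. Moreover, if $\rho'$ is any face of $\rho$, and $\sigma'>\rho'$ has remaining vertex $u$, then the class $[X_{\sigma'}]\in N^1(X_{\rho'})$ satisfies
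\begin{equation}\label{restrict}
[X_{\sigma'}]|_{X_\rho}=
\begin{cases}
\sum_{\sigma>\rho,\ \sigma\supset\sigma'}[X_\sigma] & \text{if } u\notin\rho,\\
\nu_{\rho,u} & \text{if }\sigma'\subset\rho,\\
0&\text{otherwise.}
\end{cases}
\end{equation}

\begin{definition}
We say that $X$ satisfies the triple point formula if
\begin{equation}\label{tpf}
\sum_{u\in\sigma}\nu_{\sigma,u}+\sum_{\tau>\sigma}[X_\tau]=0
\end{equation}
in $N^1(X_\sigma)$, for every cell $\sigma$ of positive dimension.
\end{definition}

By a degeneration we will mean a connected regular scheme $\mathcal{X}$, proper and flat over a complete discrete valuation ring $R$ with residue field $k$, whose special fibre $X$ is a reduced simple normal crossings divisor. Its dual complex is that of $X$. (A strictly semistable scheme over any discrete valuation ring can be brought into this form by base change, without changing the dual complex of the geometric special fibre.) The special fibre of a degeneration satisfies the triple point formula, since the left hand side of (\ref{tpf}) is the restriction of the principal divisor $\sum_iX_i$. The same holds for the special fibre of a proper, strictly semistable formal scheme.

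Let $E$ be a local system of vector spaces on $\Delta$, over $\Q$ or $\R$, and let $E_\sigma$ be its space of sections over a closed cell $\sigma$. We identify $E_\sigma$ with $E_\rho$ for each face $\rho$ of $\sigma$. We will use alternating cochains. Thus $\alpha\in C^n(\Delta,E)$ assigns an element $\alpha(v_0,\ldots,v_n)\in E_\sigma$ to each ordering of the vertices of each $n$-cell $\sigma$, and
\begin{equation}
\delta\alpha(v_0,\ldots,v_{n+1})=\sum_i(-1)^i\alpha(v_0,\ldots,\widehat{v}_i,\ldots,v_{n+1}).
\end{equation}
Whenever we use this notation, the vertices lie in some given cell, and we set $\alpha(v_0,\ldots,v_n)=0$ if one of them is repeated.

Let $T_\sigma$ be the $\Q$-vector space spanned by the differences of the vertices of $\sigma$. If $\alpha$ is an $n$-cocycle, then for every cell $\sigma$ there is a unique $A_\sigma\in\Lambda^nT_\sigma^\vee\otimes E_\sigma$ such that
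\begin{equation}
\alpha(v_0,\ldots,v_n)=\frac{1}{n!}A_\sigma(v_1-v_0,\ldots,v_n-v_0)
\end{equation}
for all vertices $v_0,\ldots,v_n$ of $\sigma$. Indeed, the formula for one fixed $v_0$ defines $A_\sigma$, and the cocycle condition then gives it in general. In this way cocycles correspond to families of constant forms on the cells, compatible with restriction to faces, and a cocycle is recovered from its form by integration.

Hence cocycles $\alpha\in C^a(\Delta,E)$ and $\beta\in C^b(\Delta,F)$ have a wedge product, which is a cocycle of degree $n=a+b$ with values in $E\otimes F$. Explicitly,
\begin{equation}\label{wedge}
(\alpha\wedge\beta)(v_0,\ldots,v_n)=\frac{a!\,b!}{n!}\sum_{I,J}\mathrm{sgn}(I,J)\,\alpha(v_0,v_I)\otimes\beta(v_0,v_J),
\end{equation}
where $(I,J)$ runs over the $(a,b)$-shuffles of $\{1,\ldots,n\}$. Since this is just the formula for evaluating a product of alternating forms, it remains valid when there are repetitions among the $v_i$.

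\begin{lemma}\label{cup}
The cocycle $\alpha\wedge\beta$ represents the cup product of the classes of $\alpha$ and $\beta$.
\end{lemma}

\begin{proof}
Each total order on the vertices of $\Delta$ gives an Alexander--Whitney cocycle representing the cup product. The average of these over all orders takes $(v_0,\ldots,v_n)$ to
\begin{equation}
\frac{1}{(n+1)!}\sum_{\pi\in S_{n+1}}\mathrm{sgn}(\pi)\,\alpha(v_{\pi(0)},\ldots,v_{\pi(a)})\otimes\beta(v_{\pi(a)},\ldots,v_{\pi(n)}).
\end{equation}
Fix the vertex $v_{\pi(a)}$, and move it to the front. This changes both $\mathrm{sgn}(\pi)$ and the first factor by $(-1)^a$, so by (\ref{wedge}) the terms with a given $v_{\pi(a)}$ add up to $n!\,(\alpha\wedge\beta)(v_0,\ldots,v_n)$. There are $n+1$ choices for this vertex, and so the average is $\alpha\wedge\beta$.
\end{proof}

\section{Harmonic forms}

Throughout this section we suppose that $X$ is projective and satisfies the triple point formula. We will characterize harmonic forms by a condition on divisor classes, and then check that this condition is preserved by products.

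\subsection{The definition of harmonic forms}

Fix an ample line bundle $L$ on $X$, and for an $n$-cell $\sigma$ let $w_\sigma=(L^{d-n}\cdot X_\sigma)>0$. A Hilbert local system will mean a local system of real Hilbert spaces, with isometric transition maps. For such an $E$, the formula
\begin{equation}
\langle\alpha,\beta\rangle=\sum_{\dim\sigma=n}w_\sigma\langle\alpha(\sigma),\beta(\sigma)\rangle
\end{equation}
makes $C^n(\Delta,E)$ into a Hilbert space, and $\delta$ is bounded.

\begin{definition}
A cochain is harmonic if it is a cocycle and is orthogonal to all coboundaries. We denote the space of harmonic $n$-cochains by $\mathcal{H}^n(\Delta,E)$.
\end{definition}

Every cocycle is uniquely the sum of a harmonic cochain and a limit of coboundaries. Since the $w_\sigma$ are integers, the definition also makes sense with rational coefficients, and $\mathcal{H}^n(\Delta,\Q)\rightarrow H^n(\Delta,\Q)$ is an isomorphism.

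Now let $1\leq n\leq d$, and let $\alpha\in C^n(\Delta,E)$. For an $(n-1)$-cell $\rho$ with ordered vertices we define
\begin{equation}
D_\rho(\alpha)=\sum_{\sigma>\rho}[X_\sigma]\otimes\alpha(\rho,v_{\sigma/\rho})\in N^1(X_\rho)\otimes E_\rho.
\end{equation}
Pairing $\alpha$ with the coboundaries of cochains supported on a single cell, we see that $\alpha$ is orthogonal to all coboundaries if and only if
\begin{equation}\label{coclosed}
(L^{d-n}\cdot D_\rho(\alpha))=\sum_{\sigma>\rho}w_\sigma\,\alpha(\rho,v_{\sigma/\rho})=0\quad\text{for all }\rho.
\end{equation}

\subsection{A Bochner formula}

Suppose that $n\leq d-1$, so that $X_\rho$ has dimension at least $2$. Then there is a symmetric bilinear form on $N^1(X_\rho)\otimes E_\rho$ given by
\begin{equation}
Q_\rho(D\otimes e,D'\otimes e')=(D\cdot D'\cdot L^{d-n-1})\langle e,e'\rangle.
\end{equation}

\begin{lemma}\label{bochner}
For $1\leq n\leq d-1$ and any $\alpha\in C^n(\Delta,E)$ we have
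\begin{equation}
\sum_{\dim\rho=n-1}Q_\rho(D_\rho(\alpha),D_\rho(\alpha))=-\norm{\delta\alpha}^2.
\end{equation}
\end{lemma}

\begin{proof}
For an $(n+1)$-cell $\tau=(v_0,\ldots,v_{n+1})$, write $a_{\tau,i}=(-1)^i\alpha(v_0,\ldots,\widehat{v}_i,\ldots,v_{n+1})$, so that $\delta\alpha(\tau)=\sum_ia_{\tau,i}$. Changing the order of the vertices permutes the $a_{\tau,i}$ and multiplies them all by the same sign. The left hand side is a sum over triples $(\rho,\sigma,\sigma')$ with $\sigma,\sigma'>\rho$, and we separate it into two parts.

First consider the terms with $\sigma=\sigma'$. The self-intersection of $X_\sigma$ in $X_{\sigma\setminus u}$ is given by $\nu_{\sigma,u}$, so by (\ref{tpf}) these terms contribute
\begin{equation}
\sum_\sigma\norm{\alpha(\sigma)}^2\sum_{u\in\sigma}(\nu_{\sigma,u}\cdot L^{d-n-1})
=-\sum_\sigma\norm{\alpha(\sigma)}^2\sum_{\tau>\sigma}w_\tau
=-\sum_\tau w_\tau\sum_i\norm{a_{\tau,i}}^2.
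\end{equation}

If $\sigma\neq\sigma'$, then $X_\sigma$ and $X_{\sigma'}$ meet transversally in $X_\rho$, along the union of those $X_\tau$ with $\tau>\sigma,\sigma'$. So the remaining terms are indexed by a cell $\tau$ and an ordered pair of distinct vertices $v_i,v_j$ of $\tau$. Writing $\rho=\tau\setminus\{v_i,v_j\}$, the corresponding term is
\begin{equation}
w_\tau\langle\alpha(\rho,v_i),\alpha(\rho,v_j)\rangle=-w_\tau\langle a_{\tau,i},a_{\tau,j}\rangle,
\end{equation}
as one sees by ordering the vertices so that $\{i,j\}=\{n,n+1\}$. Adding the two parts gives $-\sum_\tau w_\tau\norm{\sum_ia_{\tau,i}}^2$.
\end{proof}

\begin{proposition}\label{balanced}
Let $1\leq n\leq d$. A cocycle $\alpha\in C^n(\Delta,E)$ is harmonic if and only if $D_\rho(\alpha)=0$ for every $(n-1)$-cell $\rho$. In particular, $\mathcal{H}^n(\Delta,E)$ does not depend on $L$.
\end{proposition}

\begin{proof}
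If every $D_\rho(\alpha)$ vanishes then $\alpha$ is harmonic by (\ref{coclosed}). Conversely, suppose that $\alpha$ is harmonic. Then (\ref{coclosed}) says that $D_\rho(\alpha)\in P_\rho\otimes E_\rho$, where $P_\rho\subset N^1(X_\rho)$ consists of the classes of degree zero with respect to $L$. If $n=d$ then $X_\rho$ is a connected smooth curve, and $P_\rho=0$. If $n<d$ then the Hodge index theorem (see \S7 of \cite{Kle71}) says that $(D\cdot D\cdot L^{d-n-1})$ is negative definite on the finite dimensional space $P_\rho$. Hence $Q_\rho$ is negative definite on $P_\rho\otimes E_\rho$. Since $\delta\alpha=0$, Lemma \ref{bochner} now forces every $D_\rho(\alpha)$ to be zero.
\end{proof}

\begin{remark}
Up to signs, $\alpha\mapsto(\delta\alpha,(D_\rho(\alpha))_\rho)$ is the differential leaving $E_1^{-n,2n}$ in the weight spectral sequence of \cite{RZ82}. This is why the proposition corresponds to the isomorphism between the parts of weights $2n$ and $0$ in the $n$th cohomology of the generic fibre. We will not need this interpretation.
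\end{remark}

\subsection{Products}

For Hilbert local systems $E$ and $F$, we will write $E\hot F$ for the Hilbert space tensor product. It contains the algebraic tensor product $E\otimes F$.

\begin{theorem}\label{product}
If $\alpha\in\mathcal{H}^a(\Delta,E)$ and $\beta\in\mathcal{H}^b(\Delta,F)$, then $\alpha\wedge\beta\in\mathcal{H}^{a+b}(\Delta,E\hot F)$.
\end{theorem}

\begin{proof}
A $0$-cocycle is a global section of the local system, so the claim is clear if $a$ or $b$ is zero. It is also clear if $n=a+b>d$. Otherwise, let $\rho=(v_0,\ldots,v_{n-1})$ be an $(n-1)$-cell. By Proposition \ref{balanced} it suffices to prove that $D_\rho(\alpha\wedge\beta)=0$.

Let $S$ be the disjoint union of the set of cells $\sigma>\rho$ and the set $\{v_1,\ldots,v_{n-1}\}$. To each $s\in S$ we attach a vertex $u_s$ and a class $\xi_s\in N^1(X_\rho)$ by
\begin{equation}
(u_s,\xi_s)=\begin{cases}(v_{\sigma/\rho},[X_\sigma])&\text{if }s=\sigma,\\ (v_i,\nu_{\rho,v_i})&\text{if }s=v_i.\end{cases}
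\end{equation}
If $\rho'$ is a face of $\rho$ containing $v_0$, and $\gamma$ is a cochain of degree $\dim\rho'+1$, then (\ref{restrict}) gives
\begin{equation}\label{star}
D_{\rho'}(\gamma)|_{X_\rho}=\sum_{s\in S}\xi_s\otimes\gamma(\rho',u_s).
\end{equation}
Here $\gamma(\rho',u_s)$ is evaluated inside $\sigma$ if $s=\sigma$, and inside $\rho$ otherwise. The formula includes the case $\rho'=\rho$, in which the terms with $s=v_i$ are zero.

Apply (\ref{star}) with $\rho'=\rho$ and $\gamma=\alpha\wedge\beta$, and expand each term by (\ref{wedge}), taking $v_n=u_s$. Fix a shuffle $(I,J)$. If $n\in I$, then the factor $\beta(v_0,v_J)$ does not depend on $s$. Writing $\rho'=(v_0,v_{I\setminus\{n\}})$, the contribution of this shuffle is therefore a scalar multiple of
\begin{equation}
\sum_{s\in S}\xi_s\otimes\alpha(\rho',u_s)\otimes\beta(v_0,v_J)=D_{\rho'}(\alpha)|_{X_\rho}\otimes\beta(v_0,v_J),
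\end{equation}
which vanishes by Proposition \ref{balanced}. If $n\in J$ the same argument applies with the roles of $\alpha$ and $\beta$ exchanged.
\end{proof}

\begin{corollary}\label{euclid}
For every non-zero $x\in H^n(\Delta,\Q)$ there is a homomorphism of graded algebras $H^*(\Delta,\Q)\rightarrow\Lambda^*\Q^n$ which does not vanish on $x$.
\end{corollary}

\begin{proof}
By Theorem \ref{product} and Lemma \ref{cup}, $\mathcal{H}^*(\Delta,\Q)$ is an algebra under the wedge product, and $\mathcal{H}^*(\Delta,\Q)\rightarrow H^*(\Delta,\Q)$ is an isomorphism of algebras. The harmonic representative of $x$ is non-zero on some $n$-cell $\sigma$, and restriction of forms to $\sigma$ gives the required map to $\Lambda^*T_\sigma^\vee$.
\end{proof}

\begin{remark}
The proof exhibits $H^*(\Delta,\Q)$ as a quasi-isomorphic subalgebra of Sullivan's algebra of polynomial forms \cite{Sul77}. So $\Delta$ is formal and, if simply connected, scalable in the sense of Berdnikov and Manin \cite{BM22}. This applies to the Berkovich generic fibre of any strictly semistable formal scheme with projective special fibre. Petrov and Zavyalov ask in \cite{PZ26} whether projective reduction implies formality of the whole \'etale cohomology algebra, and our method does not answer this.
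\end{remark}

\section{Proper degenerations}

In this section we remove the projectivity hypothesis for algebraic degenerations. It is convenient to isolate the property that we will actually use.

\begin{definition}
A finite CW complex $M$ is projectively dominated if there exists a projective simple normal crossings variety satisfying the triple point formula, with dual complex $\Delta$, and a map $f:\Delta\rightarrow M$ such that $f^*:H^*(M,E)\rightarrow H^*(\Delta,f^*E)$ is injective for every local system $E$ of $\Q$-vector spaces.
\end{definition}

This only depends on the homotopy type of $M$, so it also makes sense for closed manifolds. The conclusion of Corollary \ref{euclid} clearly holds for any projectively dominated complex.

\begin{lemma}\label{covers}
A finite cover of a projectively dominated complex is projectively dominated.
\end{lemma}

\begin{proof}
Let $p:M'\rightarrow M$ be the cover, and $\Delta'\rightarrow\Delta$ its pull-back. The latter gives a locally constant sheaf of finite sets on the poset of strata, and hence a Zariski locally trivial finite cover $X'\rightarrow X$ with dual complex $\Delta'$. The variety $X'$ is projective, and it satisfies the triple point formula because each of its strata maps isomorphically to a stratum of $X$. Finally $H^*(M',E)=H^*(M,p_*E)$, and similarly for $\Delta'$.
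\end{proof}

\begin{proposition}\label{proper}
The dual complex of any degeneration is projectively dominated.
\end{proposition}

\begin{proof}
Let $\mathcal{X}/R$ be a degeneration, with generic fibre $\mathcal{X}_\eta$ and dual complex $\Delta_{\mathcal{X}}$. By \S5 of \cite{Ber99}, $\Delta_{\mathcal{X}}$ embeds into the Berkovich space $\mathcal{X}_\eta^\an$ as a strong deformation retract. Its points are valuations on the function field, so it is contained in $U^\an$ for any dense open $U\subset\mathcal{X}_\eta$. By Theorem 6.5 of \cite{dJ96} there is an alteration $\mathcal{Y}\rightarrow\mathcal{X}$, where $\mathcal{Y}$ is a projective degeneration over a finite extension of $R$. It therefore suffices to show that $g:\mathcal{Y}_\eta^\an\rightarrow\mathcal{X}_\eta^\an$ is injective on the cohomology of any topological local system $E$ of $\Q$-vector spaces.

Choose $U$ such that its preimage $V\subset\mathcal{Y}_\eta$ is finite and flat over $U$, of degree $m$ say. Restriction from $\mathcal{X}_\eta^\an$ to $U^\an$ is injective on cohomology, since restriction to $\Delta_{\mathcal{X}}\subset U^\an$ is an isomorphism. The map $g:V^\an\rightarrow U^\an$ is proper with finite fibres, and so $H^*(V^\an,g^*E)=H^*(U^\an,g_*g^*E)$. Locally on $U^\an$, a section of $g_*g^*E$ over an open set $W$ is given by a finite partition of $g^{-1}(W)$ into open sets $W_j$, together with sections $e_j\in E(W)$. Each $W_j$ is finite and flat over $W$, of locally constant degree $m_j$, and sending the section to $\sum_jm_je_j$ defines a map $g_*g^*E\rightarrow E$. Its composite with $E\rightarrow g_*g^*E$ is multiplication by $m$. Hence $H^*(U^\an,E)\rightarrow H^*(V^\an,g^*E)$ is injective, and the result follows.
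\end{proof}

\section{Homotopy obstructions for manifolds}

We now suppose that $M$ is a closed, connected $n$-manifold which is projectively dominated. By Proposition \ref{proper}, this is the case whenever $M$ is homotopy equivalent to the dual complex of a degeneration. We write $\Gamma=\pi_1(M)$.

\subsection{Betti numbers}

\begin{theorem}\label{betti}
If $M$ is orientable, then there is an injective homomorphism of graded algebras $H^*(M,\Q)\rightarrow\Lambda^*\Q^n$. In particular $b_i(M)\leq\binom{n}{i}$ for all $i$.
\end{theorem}

\begin{proof}
By Corollary \ref{euclid} there is such a homomorphism which is non-zero on $H^n(M,\Q)$. By Poincar\'e duality, every non-zero homogeneous ideal of $H^*(M,\Q)$ contains $H^n(M,\Q)$, so the kernel is zero.
\end{proof}

The same argument gives Cartwright's conjecture, in the following stronger form.

\begin{corollary}\label{cartwright}
Let $\Delta$ be the dual complex of a degeneration, and $\Sigma$ a closed surface with $\chi(\Sigma)<0$. Then $\pi_1(\Delta)$ is not isomorphic to $\pi_1(\Sigma)$. In particular, $\Delta$ is not homotopy equivalent to $\Sigma$.
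\end{corollary}

\begin{proof}
Suppose that it is. Using Lemma \ref{covers}, we may replace $\Delta$ by a finite cover, which is still projectively dominated, and assume that $\Sigma$ is orientable of genus at least $2$. Since $\Sigma$ is aspherical, there is a map $\Delta\rightarrow\Sigma$ inducing an isomorphism on $\pi_1$, and such a map is injective on $H^2$. So we get a homomorphism $H^*(\Sigma,\Q)\rightarrow\Lambda^*\Q^2$ which is non-zero in degree $2$. As above it is injective, which contradicts $b_1(\Sigma)\geq4$.
\end{proof}

\subsection{Infinite dimensional coefficients}

Fix a finite CW model for $M$. If $E$ is an orthogonal representation of $\Gamma$ on a real Hilbert space, then each group of cellular cochains $C^i(M,E)$ is a finite sum of copies of $E$. The differential $\delta$ and its adjoint $\delta^*$ are given by matrices over $\Z\Gamma$ which do not depend on $E$. The inner product identifies cochains with chains, and $\delta^*$ with the boundary map. Thus a cochain is harmonic, meaning that it is killed by $\delta$ and $\delta^*$, precisely when it is both a cocycle and a cycle.

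\begin{proposition}\label{finitedim}
Suppose that $M$ is orientable, and that $C^i(M,E)$ contains a non-zero harmonic cochain for some $i$. Then $E$ has a non-zero finite dimensional subrepresentation.
\end{proposition}

\begin{proof}
Let $\alpha$ be such a cochain, and $c:E\otimes E\rightarrow\R$ the inner product. Considered as a cycle, $\alpha$ is Poincar\'e dual to the class of some cocycle $\beta\in C^{n-i}(M,E)$, and $c(\alpha\cup\beta)$ takes the value $\pm\norm{\alpha}^2\neq0$ on the fundamental class.

Let $f:\Delta\rightarrow M$ be a cellular map exhibiting $M$ as projectively dominated, and let $\alpha',\beta'$ be the harmonic parts of $f^*\alpha,f^*\beta$. We can write $\alpha'=\lim\alpha_j$ and $\beta'=\lim\beta_j$, where $\alpha_j$ and $\beta_j$ are cocycles cohomologous to $f^*\alpha$ and $f^*\beta$. By Lemma \ref{cup}, each $\alpha_j\wedge\beta_j$ represents $f^*(\alpha\cup\beta)$. By (\ref{wedge}) we have $\alpha_j\wedge\beta_j\rightarrow\alpha'\wedge\beta'$ with coefficients in $E\hot E$, and also $c(\alpha_j\wedge\beta_j)\rightarrow c(\alpha'\wedge\beta')$. The real coboundaries on $\Delta$ form a closed subspace, so $c(\alpha'\wedge\beta')$ represents $f^*c(\alpha\cup\beta)\neq0$. Hence $\alpha'\wedge\beta'$ is non-zero with coefficients in $E\otimes E$, and therefore in $E\hot E$. It is harmonic by Theorem \ref{product}, so it is not a limit of coboundaries.

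Since $f^*$ is continuous on cochains, it follows that a cocycle representing $\alpha\cup\beta$ in $C^n(M,E\hot E)$ is not a limit of coboundaries either. Its harmonic part is thus non-zero. This is a cycle which pairs non-trivially with a cocycle, namely itself, and so
\begin{equation}
(E\hot E)^\Gamma\cong H_n(M,E\hot E)\neq0.
\end{equation}
In other words, there is a non-zero Hilbert--Schmidt operator $T$ on $E$ commuting with $\Gamma$. An eigenspace of $T^*T$ with non-zero eigenvalue is the required subrepresentation.
\end{proof}

We will say that zero is in the spectrum of the universal cover $\widetilde{M}$ if $\delta\delta^*+\delta^*\delta$ fails to be invertible on $C^i(M,\ell^2\Gamma)$ for some $i$. For a Riemannian manifold this is equivalent to the same condition for the Laplacian on $L^2$-forms on $\widetilde{M}$. It is known to hold if $M$ has non-positive sectional curvature, and also if $M$ is smooth and aspherical and $\Gamma$ satisfies the strong Novikov conjecture; see \cite{Lot96} and Chapter 12 of \cite{Luc02}.

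\begin{theorem}\label{npc}
Let $M$ be a closed, connected, projectively dominated manifold.
\begin{enumerate}
\item If $\Gamma$ is infinite, then all the $L^2$-Betti numbers of $M$ vanish, and $\chi(M)=0$.
\item If zero is in the spectrum of $\widetilde{M}$, then $\Gamma$ is amenable.
\item Any Riemannian metric on $M$ of non-positive sectional curvature is flat.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{covers} we may assume that $M$ is orientable. If $\Gamma$ is infinite, then $\ell^2\Gamma$ has no non-zero finite dimensional subrepresentation. So by Proposition \ref{finitedim} there are no non-zero $\ell^2$ harmonic cochains. This proves (1), since $\chi(M)$ is the alternating sum of the $L^2$-Betti numbers.

For (2), choose unit vectors $\alpha_j\in C^i(M,\ell^2\Gamma)$ such that $\delta\alpha_j$ and $\delta^*\alpha_j$ tend to zero. Let $E$ be the Hilbert space ultrapower of $\ell^2\Gamma$ along a non-principal ultrafilter. The sequence $(\alpha_j)$ defines a harmonic unit vector in $C^i(M,E)$, and so $E$ has a non-zero finite dimensional subrepresentation $V$. Then $V\otimes E$ contains $V\otimes V$, and hence a non-zero invariant vector. But $V\otimes E$ is the ultrapower of $V\otimes\ell^2\Gamma\cong(\ell^2\Gamma)^{\oplus\dim V}$. Thus $\ell^2\Gamma$ has almost invariant vectors, which is to say that $\Gamma$ is amenable.

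Finally, (3) follows from (2), because a closed non-positively curved manifold with amenable fundamental group is flat. This goes back to Avez; see \cite{AB98}.
\end{proof}

\subsection{Some examples}

We finish by checking that these results are sharp.

\begin{proposition}\label{flat}
Every closed flat manifold is homotopy equivalent to the dual complex of a projective degeneration over $\C[[t]]$.
\end{proposition}

\begin{proof}
By Bieberbach's theorems the manifold is $\R^n/\Gamma$, where, after an affine change of co-ordinates, $\Gamma\subset\Z^n\rtimes\mathrm{GL}_n(\Z)$ has translation subgroup $m\Z^n$ for some $m\geq 1$, with finite quotient $G$. Let $\Gamma$ act on the torus $\mathbb{G}_m^n$ over $\C((t))$, with $\mathrm{GL}_n(\Z)$ acting by monomial maps and $\Z^n$ by multiplying the co-ordinates by powers of $t$. The standard deformation retraction of $(\mathbb{G}_m^n)^\an$ onto its skeleton $\R^n$ is equivariant, so the action is free and the quotient is homotopy equivalent to $\R^n/\Gamma$. This remains true after any finite extension of the ground field.

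The quotient is the analytification of the smooth projective variety $A/G$, where $A$ is the $n$th power of the Tate curve with parameter $t^m$. By the semistable reduction theorem, $A/G$ becomes the generic fibre of a projective degeneration after a finite extension, and the dual complex of this degeneration has the required homotopy type.
\end{proof}

So tori attain the bounds in Theorem \ref{betti}, and a closed non-positively curved manifold has the homotopy type of the dual complex of a degeneration if and only if it is flat. The sphere and the real projective plane arise from degenerations of K3 and Enriques surfaces (see \cite{Mor81}). Hence the closed surfaces which occur up to homotopy are exactly these two, the torus and the Klein bottle.

The obstructions are not only about fundamental groups. The wedge pairing on $\Lambda^2\R^4$ has signature $(3,3)$, so a closed oriented $4$-manifold which occurs must have $b_2^+\leq3$ and $b_2^-\leq3$. For example, the connected sum of four copies of $\C P^2$ is simply connected and formal, and is homeomorphic to the dual complex of a projective simple normal crossings variety. However, it is not homotopy equivalent to the dual complex of any degeneration, in any dimension or characteristic.

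\begin{remark}
These results suggest that a closed manifold homotopy equivalent to the dual complex of a degeneration might always have virtually abelian fundamental group. We have not been able to prove this.
\end{remark}

\end{document}
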